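\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\1}{\mathds{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
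\newcommand{\db}{\bar{\partial}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\ex}[1]{\left\langle #1 \right\rangle}
\newcommand{\keyword}[1]{\textbf{#1}}

\title[Stability of the attractive anyon gas]{Read--Rezayi clustering and stability\\ of the attractive anyon gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
We study $N$ pointlike anyons with statistics parameter $0<\alpha<2$ and the attractive supersymmetric contact interaction. This is the many-body system behind the self-dual Jackiw--Pi model, whose average-field energy loses all coercivity once the total flux reaches two units. Let $k$ be the largest integer below $2/\alpha$, and let $\sigma=2/k-\alpha$. The first main result determines the ground states in a constant magnetic field $B>0$. They are exactly the $k$th Read--Rezayi states, the gap above them is $2B$ for every $N$, and their maximal density on large scales is $B/(2\pi\sigma)$. The second main result is that, without a field, the gas obeys a Lieb--Thirring inequality for every $\alpha$, uniformly in $N$. The optimal constant lies between $c\sigma^6$ and $8\alpha\sigma$. It is therefore positive everywhere, but tends to zero as $\alpha$ increases to any of the values $2/k$. As an application, the gas remains stable of the second kind under a weak additional pair attraction, for which the average-field theory predicts collapse.
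\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

We treat two questions about a gas of attractive anyons, and answer them in Theorems~\ref{thm:landau} and~\ref{thm:stability}. The first belongs to complex analysis. It asks which symmetric holomorphic functions are square integrable against a negative power of the Vandermonde determinant, and its answer gives the ground states of the gas in a magnetic field. The second belongs to the theory of stability of matter. It asks whether the gas, with no field at all, resists compression in the way that a Fermi gas does. The two are linked by H\"ormander's estimate for the $\db$-equation. This estimate applies because the interaction is attractive, and it turns the rigidity of holomorphic functions into a lower bound for the energy of arbitrary states.

We first define the model, and then state each result together with its background and the ideas of its proof.

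\subsection{The attractive anyon gas}

In the average-field description, a gas of anyons carrying $\beta\ge0$ flux units in total is represented by one function $u\in H^1(\R^2)$ with $\int|u|^2=1$. Its energy per particle is
\begin{equation}\label{eq:af}
\cE_{\beta,\gamma}[u]=\int_{\R^2}\Bigl[\bigl|(\nabla+\ii\beta\bA[|u|^2])u\bigr|^2-\gamma|u|^4\Bigr],
\qquad \bA[\varrho]=\nabla^\perp\log|\cdot|*\varrho .
\end{equation}
Ataei, Lundholm and Nguyen \cite{ALN24} studied the largest coupling $\gamma_*(\beta)$ for which \eqref{eq:af} is non-negative. They proved that $\gamma_*(\beta)>2\pi\beta$ for $\beta<2$, and that $\gamma_*(\beta)=2\pi\beta$ for $\beta\ge2$. In the latter range, states of zero energy exist exactly when $\beta\in2\N$. These are the solitons of Jackiw and Pi \cite{JP90}, and they form the nonlinear Landau levels of \cite{ALN24,AEG25}.

A gas of $N$ anyons with a fixed statistics parameter $\alpha>0$ has $\beta=\alpha(N-1)$, which is larger than $2$ when $N$ is large. At the self-dual coupling $\gamma=2\pi\beta$, the functional \eqref{eq:af} therefore places every large gas exactly on the edge of collapse. To decide whether the gas is stable one has to return to the many-body Hamiltonian. With an external field $B\ge0$, it is formally
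\begin{equation}\label{eq:formal}
H_B=\sum_{j=1}^N\Bigl[\Bigl(-\ii\nabla_j+\alpha\bA_j+\frac B2\bx_j^\perp\Bigr)^2-B\Bigr]
-4\pi\alpha\sum_{i<j}\delta_0(\bx_i-\bx_j),
\end{equation}
acting on symmetric functions, where $\bA_j=\sum_{i\ne j}(\bx_j-\bx_i)^\perp/|\bx_j-\bx_i|^2$. This is a sum of Pauli operators. We define it through the supersymmetric factorization of Aharonov and Casher \cite{AC79}, as Erd\H{o}s and Vougalter \cite{EV02} did for one particle in a singular field. We identify $\bx_j\in\R^2$ with $z_j\in\C$, and write $Z=(z_1,\dots,z_N)$ and $\db_j=\partial/\partial\bar z_j$.

\begin{definition}[Energy form]\label{def:form}
Let $0<\alpha<2$ and $B\ge0$, and put
\[
W_N(Z):=\prod_{i<j}|z_i-z_j|^{-2\alpha},\qquad w_B(Z):=W_N(Z)\,e^{-B|Z|^2/2}.
\]
Every $\Psi\in L^2_\sym(\C^N)$ can be written as $\Psi=w_B^{1/2}\,\overline F$ with $F\in L^2_\loc(\C^N)$. The \keyword{energy} of $\Psi$ is
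\begin{equation}\label{eq:form}
\cQ_B[\Psi]:=4\sum_{j=1}^N\int_{\C^N}|\db_jF|^2\,w_B .
\end{equation}
The form domain consists of all $\Psi$ for which the distributions $\db_jF$ belong to $L^2(w_B)$. We let $H_B$ be the associated self-adjoint operator, and write $\cQ=\cQ_0$.
\end{definition}

This definition involves no arbitrary choice. If each flux and each $\delta_0$ in \eqref{eq:formal} is smeared over a disk of radius $R$, one obtains the extended anyons of \cite{ALG25} with spin-orbit coupling $g=-2$, and these converge to $H_B$ as $R\to0$; see Proposition~\ref{prop:point}.

For $N=2$ all self-adjoint realizations of the anyon Hamiltonian are known \cite{CO18}. When $\alpha<1$, ours is the one whose wave functions behave like $|z_1-z_2|^{-\alpha}$, and such particles are called kreinyons in \cite{ALG25}. Quadratic forms for general $N$ were proposed in \cite{DFT97}, but little is known about the spectrum. The main piece of information is a family of explicit singular solutions \cite{MLBD92}, the simplest of which is $W_N^{1/2}e^{-|Z|^2/2}$. It ceases to be square integrable when $\alpha N\ge2$. Doroud, Tong and Turner \cite{DTT16} discussed this loss of normalizability and suggested that it is related to the Jackiw--Pi solitons. Our results concern all $N$, and their main content lies beyond this threshold.

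\begin{definition}\label{def:k}
The \keyword{cluster size} $k$ and the \keyword{residual statistics} $\sigma$ are defined by
\begin{equation}\label{eq:k}
k\in\N,\qquad \frac2{k+1}\le\alpha<\frac2k,\qquad \sigma:=\frac2k-\alpha\in(0,1].
\end{equation}
\end{definition}

The one-body density of a normalized $\Psi$ is denoted by $\varrho_\Psi$, so that $\int\varrho_\Psi=N$. We write $D(x,R)$ for the open disk with center $x$ and radius $R$.

\subsection{The Landau level problem}

\begin{definition}\label{def:cluster}
A symmetric holomorphic function of $n$ variables is \keyword{$k$-clustering} if it vanishes whenever $k+1$ of its variables coincide. For $n\le k$ this is no condition. The \keyword{Read--Rezayi ideal} $\cI_k(n)$ consists of the $k$-clustering symmetric polynomials.
\end{definition}

These are the polynomials of the quantum Hall states of Read and Rezayi \cite{RR99}, together with all their quasihole excitations. The case $k=1$ is Laughlin's, and the case $k=2$ is that of Moore and Read \cite{MR91}.

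\begin{maintheorem}[Many-body Landau level]\label{thm:landau}
Let $0<\alpha<2$ and $B>0$. The following holds.
\begin{enumerate}[label=(\roman*)]
\item For every $N$, the kernel of $H_B$ is the closure of $\{w_B^{1/2}\,\overline F: F\in\cI_k(N)\}$.
\item For every $N$, the lowest nonzero point of the spectrum of $H_B$ is $2B$.
\item The ground states are incompressible, in the sense that
\begin{equation}\label{eq:incompressible}
\lim_{L\to\infty}\ \sup_{N,\,\Psi,\,x}\ \frac1{\pi L^2}\int_{D(x,L)}\varrho_\Psi=\frac{B}{2\pi\sigma},
\end{equation}
where the supremum is over all $N$, all normalized $\Psi\in\ker H_B$ and all $x\in\C$.
\end{enumerate}
\end{maintheorem}

The proof is given in Section~\ref{sec:landau}.

\begin{remark}[Clustering without a many-body force]
Read--Rezayi states are usually obtained from a $(k+1)$-body repulsion which is put in by hand. Here they are selected by square integrability alone. For example, attractive anyons with $2/3\le\alpha<1$ have exactly the Moore--Read ground states, multiplied by $W_N^{1/2}$. Exactly solvable models of Hall states with attached flux go back to Greiter and Wilczek \cite{GW92}. Part (ii) concerns the operator \eqref{eq:formal}, and says nothing about the gap of the usual pseudopotential Hamiltonians.
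\end{remark}

\begin{remark}[Flux quantization]
The smallest Jackiw--Pi soliton carries two flux units, and $k$ is the largest number of particles whose flux stays below that value. A state of $n$ full clusters, $N=nk$, has flux $\alpha N=2n-\sigma N$. The quantized values $\beta=2n$ of \cite{ALN24} thus reappear in the limit $\sigma\to0$, in which the density bound \eqref{eq:incompressible} disappears.
\end{remark}

\begin{remark}[Related results]
Part (i) computes the symmetric part of a multiplier ideal of the braid arrangement. General formulas for multiplier ideals of arrangements are due to Musta\c{t}\u{a} \cite{Mus06}, and a counterpart of (i) for integrals over $\R^N$ appears in the work of Etingof and Stoica \cite{ES09}. The lower bound on the degree in $\cI_k(N)$ that we use is due to Feigin and Stoyanovsky \cite{FS94}. For Laughlin states, the bound in (iii) is a theorem of Lieb, Rougerie and Yngvason \cite{LRY19}, proved by means of the plasma analogy. Our argument is different and applies to every $k$ and every real $\alpha<2/k$; see Proposition~\ref{prop:incompressible}. In particular it covers the usual Read--Rezayi states of bosons ($\alpha=0$) and of electrons ($\alpha=-1$).
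\end{remark}

\subsection{The stability problem}

We now switch off the field. The many-body counterpart of the margin $\gamma_*(\beta)-2\pi\beta$ is the following constant.

\begin{definition}
The \keyword{Lieb--Thirring constant} of the attractive anyon gas is
\[
K(\alpha):=\inf\Bigl\{\frac{\cQ[\Psi]}{\int_{\C}\varrho_\Psi^2}: N\ge1,\ \Psi\in L^2_\sym(\C^N),\ \|\Psi\|_{L^2}=1,\ \cQ[\Psi]<\infty\Bigr\}.
\]
\end{definition}

The corresponding constant vanishes for free bosons. Its positivity for fermions is the kinetic energy inequality of Lieb and Thirring \cite{LT75}.

\begin{maintheorem}[Many-body magnetic stability]\label{thm:stability}
There is a universal constant $c>0$ such that, for every $0<\alpha<2$,
\begin{equation}\label{eq:main}
c\,\sigma^6\le K(\alpha)\le 8\alpha\sigma .
\end{equation}
In particular, every normalized state of any number of particles satisfies
\begin{equation}\label{eq:LT}
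\cQ[\Psi]\ge c\,\sigma^6\int_{\C}\varrho_\Psi^2 .
\end{equation}
The function $K$ is positive on $(0,2)$, but it tends to zero as $\alpha$ increases to $2/m$, for every $m\in\N$. It is thus discontinuous at $\alpha=1,\frac23,\frac12,\frac25,\dots$
\end{maintheorem}

The proof is given in Section~\ref{sec:stability}. By \eqref{eq:LT}, a gas of $N$ particles confined to a region $\Omega$ has energy at least $c\sigma^6N^2/|\Omega|$, which is the order of the Fermi energy.

\begin{remark}[Earlier inequalities]
For ideal anyons, defined by the Friedrichs extension, a Lieb--Thirring inequality was proved by Lundholm and Solovej \cite{LS13} for odd-numerator rational $\alpha$, and by Lundholm and Seiringer \cite{LS18} for all non-bosonic $\alpha$. Extended anyons based on fermions were treated in \cite{GR23}. These results rest on the diamagnetic inequality and on a positive Neumann energy for a few particles in a box. Neither is available for \eqref{eq:form}, whose restriction to a disk vanishes on an infinite-dimensional space for every particle number. The form of ideal anyons is a restriction of $\cQ$, so \eqref{eq:LT} contains the inequality of \cite{LS18}, with a worse constant. We are not aware of an earlier inequality of this type for the attractive gas.
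\end{remark}

\begin{remark}[Comparison with the average field]
For $\alpha\le1$ we have $\sigma\le\alpha^2$, and hence $K(\alpha)\le8\alpha^3$. The functional \eqref{eq:af} describes contributions of order $\alpha$ to the coefficient of $\int\varrho^2$. The pressure of the gas is too small to be seen in it, in agreement with $\gamma_*(\beta)=2\pi\beta$.
\end{remark}

\begin{remark}[The exponent]
We do not expect the power $6$ to be optimal. For ideal anyons the constant vanishes linearly at the bosonic point \cite{LS18}. We leave open whether $K$ vanishes linearly in $\sigma$ for every $k$.
\end{remark}

The proof of \eqref{eq:LT} runs as follows. Consider the particles inside a disk, with the others held fixed. Since $-\log W_N$ is plurisubharmonic, H\"ormander's estimate shows that a state of small energy is close to a holomorphic one. A holomorphic state must be $k$-clustering, and so it vanishes to high order at the center of the disk. This outweighs the attraction by a margin $\sigma$ per pair, and yields a Riccati inequality for the number of particles in concentric disks. It follows that the expected number of particles in the middle of the disk is at most $1/\sigma$, however many lie near its boundary. We sum this exclusion principle over all positions and scales to obtain a Hardy inequality. A substitute for the diamagnetic inequality then comes from translating whole groups of particles, which leaves the singular weight inside each group unchanged.

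\subsection{Stability beyond the self-dual coupling}

Suppose that a pair attraction $-v$, with $v$ continuous and $v(0)>0$, is added to the Hamiltonian. A Jackiw--Pi soliton can be shrunk at no cost until it lies within the range of $v$. The average-field approximation therefore predicts a total energy of order $-N^2$, however weak $v$ is. For the actual gas this prediction is false.

\begin{maintheorem}[Stability of the second kind]\label{thm:second}
There are universal constants $c,C>0$ with the following property. Let $0<\alpha<2$. Let $V$ be a real potential with $V_-\in L^2(\C)$, and let $v\ge0$ be bounded, radial and non-increasing, with $\int v\le c\sigma^3$. Then every normalized $\Psi$ in the form domain satisfies
\[
\cQ[\Psi]+\int_\C V\varrho_\Psi-\sum_{i<j}\int_{\C^N}v(z_i-z_j)|\Psi|^2
\ge-\frac C{\sigma^6}\int_\C V_-^2-\frac C\sigma\|v\|_{L^\infty}N .
\]
\end{maintheorem}

\section{The many-body Landau level}\label{sec:landau}

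This section contains the proof of Theorem~\ref{thm:landau}. Lemmas~\ref{lem:projection}, \ref{lem:integrability} and~\ref{lem:virial} are also the input for Section~\ref{sec:stability}.

\subsection{Preliminary observations}

We use the one-body factorization identity \cite{AC79,ALN24}. If $\Omega\subseteq\C$ is open, $\phi\in C^{1,1}_\loc(\Omega;\R)$, and $u\in H^1$ has compact support in $\Omega$, then
\begin{equation}\label{eq:factor}
\int_\Omega\Bigl[\bigl|(\nabla+\ii\nabla^\perp\phi)u\bigr|^2-(\Delta\phi)|u|^2\Bigr]
=4\int_\Omega\bigl|\db(e^\phi\bar u)\bigr|^2e^{-2\phi}.
\end{equation}
Let $\ell_R$ be the convolution of $\log|\cdot|$ with $(\pi R^2)^{-1}\1_{D(0,R)}$. Let $H_B^R$ be the self-adjoint operator obtained from \eqref{eq:formal} by using $\bA_j=\sum_{i\ne j}\nabla^\perp\ell_R(\bx_j-\bx_i)$ and replacing $\delta_0$ by $(\pi R^2)^{-1}\1_{D(0,R)}$.

\begin{proposition}[Point limit]\label{prop:point}
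The form $\cQ_B$ is densely defined and closed, and $H_B^R\to H_B$ in the strong resolvent sense as $R\to0$.
\end{proposition}

\begin{proof}
The domain contains the symmetric smooth functions with compact support away from the diagonals. Since $w_B^{-1}$ is locally bounded, convergence in $L^2(w_B)$ implies convergence in $L^2_\loc$, and so the form is closed.

Put $w^R=\exp\bigl(-2\alpha\sum_{i<j}\ell_R(z_i-z_j)-B|Z|^2/2\bigr)$. By \eqref{eq:factor} in each variable, the form $\cQ^R$ of $H_B^R$ is given by \eqref{eq:form} with $w^R$ in place of $w_B$. The domains agree as well, because cutting off and mollifying shows that the compactly supported $H^1$ functions are a core for both forms. As $R\downarrow0$, the weight $w^R$ increases to $w_B$, and $(w^R)^{-1/2}\to w_B^{-1/2}$ locally uniformly.

If $\Psi=w_B^{1/2}\overline F$ is in the domain, then $\Psi_R=(w^R)^{1/2}\overline F$ satisfies $\Psi_R\to\Psi$ and $\cQ^R[\Psi_R]\to\cQ_B[\Psi]$. Conversely, suppose that $\Psi_R=(w^R)^{1/2}\overline{F_R}$ converges weakly to $\Psi=w_B^{1/2}\overline F$ with bounded energy. Then $F_R\to F$ weakly in $L^2_\loc$. For each fixed $R'$, lower semicontinuity gives
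\[
4\sum_j\int|\db_jF|^2w^{R'}\le\liminf_{R\to0}\cQ^R[\Psi_R].
\]
Letting $R'\to0$, we find $\cQ_B[\Psi]\le\liminf\cQ^R[\Psi_R]$. These two properties constitute Mosco convergence, which is equivalent to strong resolvent convergence \cite{Mos94}.
\end{proof}

The main external tool is the following theorem, which allows singular weights.

\begin{theorem}[H\"ormander {\cite[Theorem~2.2.1$'$]{Hor65}}]\label{thm:hormander}
Let $\Omega\subseteq\C^n$ be open and pseudoconvex, and suppose that $\varphi-t|Z|^2$ is plurisubharmonic on $\Omega$, where $t>0$. If $\omega=\sum_j\omega_j\,\dd\bar z_j$ is $\db$-closed and has coefficients in $L^2(\Omega,e^{-\varphi})$, then $\db h=\omega$ has a solution with
\[
\int_\Omega|h|^2e^{-\varphi}\le\frac1t\sum_j\int_\Omega|\omega_j|^2e^{-\varphi}.
\]
\end{theorem}

\begin{lemma}[Distance to holomorphic states]\label{lem:projection}
Let $\alpha>0$, and let $D$ be a disk of radius $R$. Let $G\in L^2(D^n,W_n)$ be symmetric, with $\db_jG\in L^2(D^n,W_n)$ for all $j$. Then the orthogonal projection $G_0$ of $G$ onto the holomorphic functions is symmetric, and
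\[
\int_{D^n}|G-G_0|^2W_n\le3nR^2\sum_j\int_{D^n}|\db_jG|^2W_n .
\]
\end{lemma}

\begin{proof}
The projection commutes with permutations. By scaling and translation, let $D$ be the unit disk. The function $-\log W_n=2\alpha\sum_{i<j}\log|z_i-z_j|$ is plurisubharmonic. Apply Theorem~\ref{thm:hormander} to $\omega=\db G$ with $\varphi=-\log W_n+|Z|^2/n$ and $t=1/n$. Then $G-h$ is holomorphic, and the estimate follows because $\frac13\le e^{-|Z|^2/n}\le1$ on $D^n$.
\end{proof}

\subsection{Clustering polynomials}

In this subsection and the next, $k\ge1$ is any integer, $\alpha$ is any real number with $\alpha<2/k$, and $\sigma=2/k-\alpha$. Define
\[
d_k(n):=2\sum_{j=0}^{n-1}\Bigl\lfloor\frac jk\Bigr\rfloor,
\qquad
\lambda(n):=n+d_k(n)-\frac\alpha2n(n-1).
\]
If $n=qk+r$ with $0\le r<k$, then $d_k(n)=kq(q-1)+2qr$, and hence
\begin{equation}\label{eq:lambda}
\lambda(n)=q+\frac{r(k+1-r)}k+\frac\sigma2n(n-1).
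\end{equation}
We read off that
\begin{equation}\label{eq:lambda-bounds}
\lambda(n)>1\ \text{ for } n\ge2,
\qquad\text{and}\qquad
2\lambda(n)\ge\sigma n^2+\alpha n\ \text{ for } n\ge0,
\end{equation}
with equality in the last bound when $k$ divides $n$.

The next lemma is known \cite{FS94}, and we include a short proof.

\begin{lemma}[Minimal degree]\label{lem:degree}
Every nonzero $F\in\cI_k(n)$ has degree at least $d_k(n)$. Consequently, a $k$-clustering function vanishes to order at least $d_k(n)$ at each point $(x,\dots,x)$ of its domain.
\end{lemma}

\begin{proof}
We use induction on $n$, for all $k$ at once. There is nothing to prove if $n\le k$. Otherwise, let $m\le k$ be the largest integer for which
\[
P(x,y):=F(\underbrace{x,\dots,x}_{m},y_1,\dots,y_{n-m})
\]
is not identically zero. Then $F\in\cI_m(n)$, so $P$ vanishes at $y_1=x$. Differentiating this identity in $x$ and using the symmetry of $F$, we see that $\partial P/\partial y_1$ vanishes there too. Hence $P=\prod_i(y_i-x)^2\,G(x,y)$ for a polynomial $G$. For a suitable $x$, the polynomial $G(x,\cdot)$ is a nonzero element of $\cI_m(n-m)$. By induction,
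\[
\deg F\ge2(n-m)+d_m(n-m)=d_m(n)\ge d_k(n).
\]
For the last assertion, note that each homogeneous term in the Taylor expansion at $(x,\dots,x)$ belongs to $\cI_k(n)$.
\end{proof}

The bound is attained by the Read--Rezayi polynomial, which we write as in \cite{CGT01}:
\begin{equation}\label{eq:RR}
F_N(Z):=\sum_{S_1,\dots,S_k}\ \prod_{a=1}^k\ \prod_{\substack{i,j\in S_a\\ i<j}}(z_i-z_j)^2 .
\end{equation}
The sum runs over the partitions of $\{1,\dots,N\}$ into $k$ classes, possibly empty, whose sizes differ by at most one. This polynomial is translation invariant and homogeneous of degree $d_k(N)$. It is $k$-clustering by the pigeonhole principle, and it is positive when the $z_j$ are real and distinct.

\begin{lemma}[Integrability]\label{lem:integrability}
The following holds.
\begin{enumerate}[label=(\roman*)]
\item Suppose also that $\alpha\ge2/(k+1)$, and let $U\subseteq\C$ be open. Then every symmetric holomorphic function in $L^2(U^n,W_n)$ is $k$-clustering.
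\item If $F\in\cI_k(n)$, then $|F|^2W_ne^{-B|Z|^2/2}$ is integrable for every $B>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $F\ne0$ at a point with $z_1=\dots=z_{k+1}$. Near that point, $|F|^2W_n$ is bounded below by a positive multiple of $W_{k+1}(z_1,\dots,z_{k+1})$. As a function of the $k$ complex relative coordinates, $W_{k+1}$ is homogeneous of degree $-\alpha k(k+1)\le-2k$. It is therefore not integrable near the origin.

(ii) We may assume that $\alpha>0$ and that $F$ is homogeneous. By polar coordinates it then suffices to prove local integrability. We use the sector decomposition familiar from the power counting of Feynman integrals.

Given a generic configuration, build a spanning tree on $\{1,\dots,n\}$ by repeatedly joining the two closest points that lie in different components. This produces edges $e_1,\dots,e_{n-1}$. There are finitely many possible outcomes, so we may restrict to the set of configurations that give a fixed one. Let $\xi_t=z_i-z_j$ for $e_t=\{i,j\}$. Then $(z_1,\xi_1,\dots,\xi_{n-1})$ are linear coordinates, and $|\xi_1|\le\dots\le|\xi_{n-1}|$ on our set. Let $p_t$ be the number of pairs that first become connected through $e_t$. Each such pair is at distance at least $|\xi_t|$, so
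\[
W_n\le\prod_t|\xi_t|^{-2\alpha p_t}.
\]

Let $S$ be a component of the forest $\{e_1,\dots,e_t\}$. Apply Lemma~\ref{lem:degree} in the variables indexed by $S$. It shows that $F$ vanishes to order at least $d_k(|S|)$ along the subspace where these variables coincide, which is the subspace $\{\xi_s=0:e_s\subseteq S\}$. Hence every monomial $z_1^a\prod_s\xi_s^{\mu_s}$ of $F$ satisfies $\sum_{e_s\subseteq S}\mu_s\ge d_k(|S|)$. The component $S$ has $|S|-1$ edges and $|S|(|S|-1)/2$ pairs. Summing over the components and using \eqref{eq:lambda-bounds}, we obtain
\[
\sum_{s\le t}(\mu_s+1-\alpha p_s)\ge\sum_{S:\,|S|\ge2}\bigl(\lambda(|S|)-1\bigr)>0,
\qquad 1\le t\le n-1 .
\]
These are the conditions under which $\prod_s|\xi_s|^{2(\mu_s-\alpha p_s)}$ can be integrated successively in $\xi_1,\xi_2,\dots$ over $|\xi_1|\le\dots\le|\xi_{n-1}|\le L$, for any finite $L$.
\end{proof}

By scaling, $\int|F_N|^2w_B$ is a constant multiple of $B^{-\lambda(N)}$. Differentiating in $B$ gives
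\begin{equation}\label{eq:moment}
\int_{\C^N}|Z|^2|F_N|^2w_B=\frac{2\lambda(N)}B\int_{\C^N}|F_N|^2w_B .
\end{equation}

\subsection{A virial inequality}

When a probability density on configurations is understood, we write $\bP$ for probabilities and $\ex{\cdot}$ for expectations. We let $\cN(x,s)$ be the number of particles in $D(x,s)$.

\begin{lemma}[Virial inequality]\label{lem:virial}
Let $B\ge0$, and let $U$ be a disk or the whole plane. Let $F$ be $k$-clustering on $U^N$, with $\int_{U^N}|F|^2w_B=1$, and let $\varrho$ be the one-body density of $|F|^2w_B$. Fix $x\in U$ and put $n(s)=\int_{D(x,s)}\varrho$. Then, for almost every $s$ with $D(x,s)\subseteq U$,
\begin{equation}\label{eq:virial}
s\,n'(s)\ge\sigma n(s)^2+\alpha n(s)-B\int_{D(x,s)}|y-x|^2\varrho(y)\,\dd y .
\end{equation}
In particular, if $B=0$, $\alpha\ge0$ and $U=D(x,R)$, then
\begin{equation}\label{eq:schwarz}
\ex{\cN(x,R/3)}\le\frac1\sigma .
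\end{equation}
\end{lemma}

\begin{proof}
The quotient of $e^{-B|z|^2/2}$ and $e^{-B|z-x|^2/2}$ is the squared modulus of an entire function, which can be absorbed into $F$. We may therefore take $x=0$. Write $D_s=D(0,s)$ and $\cN_s=\cN(0,s)$.

Fix a set of $m$ particles, to be placed in $D_s$, and fix the positions $y_l$ of the others outside $\overline{D_s}$. The function $\prod_l(y_l-z)^{-\alpha}$ has a holomorphic branch on $D_s$. As a function of the $m$ inner variables, the probability density therefore has the form
\[
|G(Z)|^2\,W_m(Z)\,e^{-B|Z|^2/2},
\]
where $G$ is $k$-clustering on $D_s^m$. By Lemma~\ref{lem:degree} and Parseval's identity, for $0<\theta<1$,
\[
\int_0^{2\pi}|G(\theta e^{\ii\vartheta}Z)|^2\,\dd\vartheta\le\theta^{2d_k(m)}\int_0^{2\pi}|G(e^{\ii\vartheta}Z)|^2\,\dd\vartheta .
\]
The weight and the polydisk are invariant under $Z\mapsto e^{\ii\vartheta}Z$. Substituting $Z\mapsto\theta Z$, we thus get
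\[
\int_{D_{\theta s}^m}|G|^2W_me^{-B|Z|^2/2}\le\theta^{2\lambda(m)}\int_{D_s^m}|G|^2W_me^{-B\theta^2|Z|^2/2}.
\]
Integrate over the $y_l$ and sum over the sets of inner particles. With $X_s=\sum_{|z_j|<s}|z_j|^2$, the result is
\[
\bP(\cN_{\theta s}=\cN_s)\le\ex{\theta^{2\lambda(\cN_s)}e^{B(1-\theta^2)X_s/2}}.
\]
On the other hand, $n(s)-n(\theta s)\ge1-\bP(\cN_{\theta s}=\cN_s)$. We divide by $1-\theta$ and let $\theta\uparrow1$. Both $\cN_s$ and $X_s$ are bounded, so at each point of differentiability of $n$,
\[
s\,n'(s)\ge\ex{2\lambda(\cN_s)-BX_s}.
\]
Now \eqref{eq:virial} follows from \eqref{eq:lambda-bounds} and Jensen's inequality.

If $B=0$ and $\alpha\ge0$, then $-s(1/n)'\ge\sigma$ wherever $n>0$. Since $n$ is absolutely continuous and non-decreasing, integration over $(R/3,R)$ gives $n(R/3)\le1/(\sigma\log3)$.
\end{proof}

\begin{proposition}[Incompressibility]\label{prop:incompressible}
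Let $k\ge1$, $\alpha<2/k$ and $B>0$. Then \eqref{eq:incompressible} holds with the supremum taken over all $N$, all $x$, and all normalized states $w_B^{1/2}\overline F$ with $F$ entire and $k$-clustering.
\end{proposition}

\begin{proof}
We begin with a rough bound. For $L\le s\le2L$, Lemma~\ref{lem:virial} gives
\[
sn'\ge\sigma n^2-(4BL^2+|\alpha|)n .
\]
If $\sigma n(L)\ge8BL^2+2|\alpha|$, then $sn'\ge\sigma n^2/2$ on $[L,2L]$, and integration yields $\sigma n(L)\le2/\log2<3$. In all cases, and for every center,
\begin{equation}\label{eq:rough}
\sigma n(L)\le8BL^2+2|\alpha|+3 .
\end{equation}

Take any states $\Psi_j$ of the stated form, any centers $x_j$ and any $L_j\to\infty$. Put $\varrho_j(y)=\varrho_{\Psi_j}(x_j+L_jy)$. By \eqref{eq:rough}, a subsequence converges vaguely to a measure which gives each disk of radius $s$ a mass of at most $8Bs^2/\sigma$. This measure has a bounded density $\varrho_\infty$, and so integrals over disks converge. For $n_j(s)=\int_{D(x,s)}\varrho_j$, inequality \eqref{eq:virial} becomes
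\[
\sigma n_j(s)^2-B\int_{D(x,s)}|y-x|^2\varrho_j\le L_j^{-2}\bigl(s\,n_j'(s)+|\alpha|n_j(s)\bigr).
\]
Integrate against $\dd s/s$ over a compact subinterval of $(0,\infty)$. The right side tends to zero. Since the interval is arbitrary, we conclude that
\[
\sigma\Bigl(\int_{D(x,s)}\varrho_\infty\Bigr)^2\le B\int_{D(x,s)}|y-x|^2\varrho_\infty(y)\,\dd y
\qquad\text{for all $x$ and $s$}.
\]
Dividing by $s^4$ and letting $s\to0$ at a Lebesgue point, we obtain $\sigma\pi^2\varrho_\infty^2\le\frac\pi2B\varrho_\infty$. Thus
\[
\varrho_\infty\le\varrho_*:=\frac B{2\pi\sigma}\qquad\text{almost everywhere},
\]
which proves the upper bound in \eqref{eq:incompressible}.

For the lower bound, take $x_j=0$ and $N_j=\lfloor\pi\varrho_*L_j^2\rfloor$, and use the polynomials \eqref{eq:RR}. By \eqref{eq:lambda} and \eqref{eq:moment}, the masses of $\varrho_j$ tend to $\pi\varrho_*$ and their second moments tend to $\pi\varrho_*/2$. Hence every limit $\varrho_\infty\le\varrho_*$ has mass $\pi\varrho_*$ and second moment at most $\pi\varrho_*/2$. By the bathtub principle, the only such function is $\varrho_*\1_{D(0,1)}$.
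\end{proof}

\subsection{Proof of Theorem~\ref{thm:landau}}

We return to the choice \eqref{eq:k} of $k$.

\subsubsection{The kernel}
A state $\Psi=w_B^{1/2}\overline F$ has zero energy if and only if $F$ is entire. In that case $F$ is $k$-clustering, by Lemma~\ref{lem:integrability}(i) applied on bounded disks. Its homogeneous Taylor components belong to $\cI_k(N)$. By Parseval's identity for the rotations $Z\mapsto e^{\ii\vartheta}Z$, they are orthogonal and their sum converges to $F$ in $L^2(w_B)$. Conversely, every $F\in\cI_k(N)$ gives a state of zero energy by Lemma~\ref{lem:integrability}(ii). This proves (i), and (iii) is now Proposition~\ref{prop:incompressible}.

\subsubsection{The gap}
Apply Theorem~\ref{thm:hormander} on $\C^N$ to $\omega=\db F$, with $\varphi=-\log w_B$ and $t=B/2$. The projection onto the entire functions preserves symmetry, so
\[
\operatorname{dist}(\Psi,\ker H_B)^2\le\frac2B\sum_j\int|\db_jF|^2w_B=\frac{\cQ_B[\Psi]}{2B}.
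\]
Hence $H_B\ge2B$ on the orthogonal complement of the kernel.

To see that equality occurs, let $\zeta=N^{-1/2}\sum_jz_j$ and take $F=\bar\zeta F_N$. In coordinates consisting of $\zeta$ and the relative positions, $F_N$ and $W_N$ do not depend on $\zeta$. Integrating first in $\zeta$, we find that $F$ is orthogonal to every entire function in $L^2(w_B)$, and that
\[
\int|F|^2w_B=\frac2B\int|F_N|^2w_B,\qquad 4\sum_j\int|\db_jF|^2w_B=4\int|F_N|^2w_B .
\]
The quotient is $2B$, which proves (ii). \qed

\section{Many-body magnetic stability}\label{sec:stability}

We prove Theorems~\ref{thm:stability} and~\ref{thm:second} in the following steps.
\begin{itemize}
\item We combine Lemmas~\ref{lem:projection} and~\ref{lem:virial} into an exclusion principle on a single disk.
\item We sum it over all disks, which gives a Hardy inequality for the distance from a particle to its $M$th nearest neighbor, with $M$ of order $1/\sigma$.
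\item We use the Hardy inequality to bound the gradient of a density comparable to $\varrho_\Psi$.
\item We conclude by a covering argument, and obtain the upper bound from the states \eqref{eq:RR}.
\end{itemize}

Throughout, $B=0$, the numbers $k$ and $\sigma$ are given by \eqref{eq:k}, and $C$ denotes universal constants. We fix a normalized state $\Psi=W_N^{1/2}\overline F$ of finite energy. Probabilities and expectations refer to $|\Psi|^2$. We write $\varrho=\varrho_\Psi$ and
\[
\tau_j:=4|\db_jF|^2W_N,\qquad\text{so that}\qquad\cQ[\Psi]=\sum_j\int_{\C^N}\tau_j .
\]

\subsection{Local exclusion}

\begin{lemma}[Local exclusion]\label{lem:exclusion}
Let $D=D(x,R)$. Let $E\subseteq\C^N$ be a Borel set which is invariant under moving the particles that lie in $D$ to other positions in $D$, and suppose that $\cN(x,R)\le n_0$ on $E$. Then, for every $m>0$,
\begin{equation}\label{eq:exclusion}
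\bP\bigl(E\cap\{\cN(x,R/3)\ge m\}\bigr)\le\frac2{\sigma m}\bP(E)+2n_0R^2\sum_j\int_E\1_D(z_j)\,\tau_j .
\end{equation}
\end{lemma}

\begin{proof}
Fix a set $S$ of $n$ particles, to be placed in $D$, and fix the positions $Y=(y_l)$ of the others outside $\overline D$. The slice $D^n\times\{Y\}$ is either contained in $E$ or disjoint from it. It suffices to prove the inequality on almost every slice contained in $E$, and we may assume that $1\le n\le n_0$.

Let $h$ be a holomorphic branch of $\prod_l(y_l-z)^{-\alpha}$ on $D$, and put
\[
G(Z):=W_{N-n}(Y)^{1/2}\,F(Z,Y)\prod_{j\in S}h(z_j),\qquad Z\in D^n .
\]
For almost every $Y$, the function $G$ is symmetric, and Fubini's theorem gives
\[
|\Psi|^2=|G|^2W_n,\qquad \tau_j=4|\db_jG|^2W_n\quad(j\in S),
\]
with both functions integrable on the slice. Let $G_0$ be the projection from Lemma~\ref{lem:projection}. It is $k$-clustering by Lemma~\ref{lem:integrability}(i), and its norm is at most that of $G$. By \eqref{eq:schwarz} and Markov's inequality,
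\begin{align*}
\int_{\{\cN(x,R/3)\ge m\}}|G|^2W_n
&\le2\int_{\{\cN(x,R/3)\ge m\}}|G_0|^2W_n+2\int_{D^n}|G-G_0|^2W_n\\
&\le\frac2{\sigma m}\int_{D^n}|G|^2W_n+\frac32nR^2\sum_{j\in S}\int_{D^n}\tau_j .
\end{align*}
Integration over $Y$ and summation over $S$ give \eqref{eq:exclusion}.
\end{proof}

The first coefficient in \eqref{eq:exclusion} is independent of $n_0$, but the second is not. To obtain bounds uniform in $N$, we shall apply the lemma at the largest scale on which a disk contains a bounded number of particles.

\subsection{A Hardy inequality}

Set
\[
M:=\lceil C_0/\sigma\rceil,
\]
where $C_0\ge324$ is a universal constant to be fixed below. Assume that $N>M$. For a given configuration, let $r(x)$ be the distance from $x\in\C$ to the $(M+1)$th nearest particle. This function is $1$-Lipschitz, it is positive when the particles are distinct, and
\begin{equation}\label{eq:r}
\cN(x,R)\le M\quad\Longleftrightarrow\quad R\le r(x).
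\end{equation}
We write $r_j=r(z_j)$. If $x\in D(z_j,r_j/2)$, then $r(x)>r_j/2>|x-z_j|$. By \eqref{eq:r}, it follows that
\begin{equation}\label{eq:overlap}
\sum_j\1_{D(z_j,r_j/2)}\le M .
\end{equation}

\begin{proposition}[Hardy inequality]\label{prop:hardy}
If $C_0$ is large enough and $N>M$, then
\begin{equation}\label{eq:hardy}
\Bigl\langle\sum_{j=1}^N r_j^{-2}\Bigr\rangle\le CM^2\,\cQ[\Psi].
\end{equation}
\end{proposition}

\begin{proof}
With $|\cdot|$ denoting area, define
\[
f(R):=\bigl\langle\,|\{x:r(x)<R\}|\,\bigr\rangle=\int_\C\bP\bigl(\cN(x,R)>M\bigr)\,\dd x,
\qquad g(R):=R^{-4}f(R).
\]
Markov's inequality gives $g(R)\le\pi NR^{-2}$.

\smallskip
\textbf{1. An a priori bound.}
Apply Lemma~\ref{lem:exclusion} with $E=\{\cN(x,R)>M\}$, $n_0=N$ and $m=M$, and integrate over $x$. Since $\sigma M\ge324$, we get
\[
g(R/3)\le\frac{162}{\sigma M}\,g(R)+162\pi N\cQ[\Psi]\le\frac12g(R)+162\pi N\cQ[\Psi].
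\]
As $g$ tends to zero at infinity, iteration shows that $g$ is bounded on $(0,\infty)$. This bound depends on $N$, and only its finiteness will be used.

\smallskip
\textbf{2. A geometric estimate.}
Put $\eta=1/288$ and $m=\eta^2M/25$. For a fixed configuration and $R>0$, let
\[
A_R:=\{x:\cN(x,\eta R)\ge m,\ r(x)<3R\}.
\]
We claim that
\begin{equation}\label{eq:geometric}
|\{x:r(x)<R\}|\le16\eta^{-2}|A_R| .
\end{equation}
Suppose that $r(x_0)<R$, so that $D(x_0,R)$ contains more than $M$ particles. This disk can be covered by at most $25\eta^{-2}$ disks of radius $\eta R/2$ with centers in $D(x_0,R)$. One of them contains at least $m$ particles. Each point $x$ of that small disk satisfies $\cN(x,\eta R)\ge m$ and $|x-x_0|<2R$, and hence belongs to $A_R$. Therefore
\[
|A_R\cap D(x_0,2R)|\ge\frac\pi4\eta^2R^2 .
\]
The integral of the left side over all $x_0\in\C$ equals $4\pi R^2|A_R|$, which proves \eqref{eq:geometric}.

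\smallskip
\textbf{3. A recursion in the scale.}
The part of $A_R$ where $r(x)<6\eta R$ has expected area at most $f(6\eta R)$. For the remaining part we apply Lemma~\ref{lem:exclusion} on the disk $D(x,3\eta R)$, with $n_0=M$ and
\[
E=\{6\eta R\le r(x)<3R\}=\{\cN(x,6\eta R)\le M<\cN(x,3R)\}.
\]
The second description shows that $E$ has the required invariance. If this event occurs and $z_j\in D(x,3\eta R)$, then $3\eta R\le r_j\le4R$ by the Lipschitz property. Define
\[
T(R):=\sum_j\int_{\C^N}\1_{\{3\eta R\le r_j\le4R\}}\,\tau_j,
\qquad\text{so that}\qquad
\int_0^\infty T(R)\frac{\dd R}R=\log\Bigl(\frac4{3\eta}\Bigr)\cQ[\Psi].
\]
Integrating \eqref{eq:exclusion} over $x$, we obtain
\[
\bigl\langle|A_R|\bigr\rangle\le f(6\eta R)+\frac2{\sigma m}f(3R)+2\pi M(3\eta R)^4\,T(R).
\]
Together with \eqref{eq:geometric}, this gives
\[
g(R)\le16\cdot6^4\eta^2\,g(6\eta R)+\frac{64800}{\eta^4\sigma M}\,g(3R)+CM\,T(R).
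\]
The first coefficient equals $1/4$. We now fix $C_0$ so large that the second is at most $1/4$. Then
\begin{equation}\label{eq:recursion}
g(R)\le\frac14g(R/48)+\frac14g(3R)+CM\,T(R).
\end{equation}

\smallskip
\textbf{4. Conclusion.}
Integrate \eqref{eq:recursion} against $\dd R/R$ over $(R_0,\infty)$, where all integrals are finite. This yields
\[
\frac12\int_{R_0}^\infty g\,\frac{\dd R}R\le\frac{\log48}4\sup g+CM\cQ[\Psi].
\]
By Step~1, the integral of $g$ against $\dd R/R$ over $(0,\infty)$ is therefore finite. We may thus integrate \eqref{eq:recursion} over $(0,\infty)$ and absorb both terms containing $g$, which gives
\[
\frac14\Bigl\langle\int_\C r(x)^{-4}\,\dd x\Bigr\rangle=\int_0^\infty g\,\frac{\dd R}R\le CM\cQ[\Psi].
\]
Finally, $r(x)\le3r_j/2$ on $D(z_j,r_j/2)$. By \eqref{eq:overlap},
\[
\sum_jr_j^{-2}\le C\sum_j\int_{D(z_j,r_j/2)}r^{-4}\le CM\int_\C r^{-4},
\]
and \eqref{eq:hardy} follows.
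\end{proof}

\subsection{The gradient of the density}

For ideal anyons, $\int|\nabla\sqrt\varrho|^2$ is bounded by the energy, by the diamagnetic and Hoffmann-Ostenhof inequalities. That argument moves one particle at a time, and here it would meet the attractive singularities at the other particles. We move a group of particles instead, and keep it away from the rest.

\begin{lemma}\label{lem:line}
Let $w(t)=a\prod_b|t-t_b|^{-2\alpha}$ on $\C$, where $a>0$ and the product is finite or empty. Suppose that $u$ and $\db u$ belong to $L^2(w)$, and that $u$ vanishes near the points $t_b$. Then $\sqrt w\,|u|\in H^1(\C)$ and
\[
\int_\C\bigl|\nabla(\sqrt w\,|u|)\bigr|^2\le4\int_\C|\db u|^2w .
\]
\end{lemma}

\begin{proof}
The function $\phi=-\frac12\log w$ is harmonic away from the $t_b$. If $u$ is smooth and has compact support away from these points, the claim follows from \eqref{eq:factor} applied to $\sqrt w\,\bar u$ and the diamagnetic inequality \cite[Theorem~7.21]{LL01}. In general, cutting off at infinity and mollifying approximates $u$ and $\db u$ in $L^2(w)$, and the left side is lower semicontinuous.
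\end{proof}

\begin{proposition}[Uncertainty principle]\label{prop:gradient}
For every $N$,
\begin{equation}\label{eq:gradient-few}
\int_\C|\nabla\sqrt\varrho|^2\le N^2\cQ[\Psi].
\end{equation}
If $N>M$, then there is a function $\tilde\varrho$ such that
\begin{equation}\label{eq:gradient}
\frac\varrho{4M}\le\tilde\varrho\le\varrho
\qquad\text{and}\qquad
\int_\C\bigl|\nabla\sqrt{\tilde\varrho}\bigr|^2\le CM^3\cQ[\Psi].
\end{equation}
\end{proposition}

\begin{proof}
For $i\in S\subseteq\{1,\dots,N\}$, we use the coordinates
\[
t=z_i,\qquad Y=\bigl((z_j-z_i)_{j\in S\setminus\{i\}},\,(z_l)_{l\notin S}\bigr).
\]
Varying $t$ translates the group $S$ rigidly. Thus $\db_t=\sum_{j\in S}\db_j$, and for almost every $Y$ the weight $W_N$ is a function of $t$ of the form in Lemma~\ref{lem:line}. Its singular points are those where a particle in $S$ meets a particle outside $S$. We also use that $\bigl|\nabla\|\Theta\|\bigr|\le\|\nabla\Theta\|$ for $H^1$ functions $\Theta$ with values in a Hilbert space.

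If $S$ consists of all particles, then $W_N$ is independent of $t$, and $\varrho(t)=\sum_i\int|\Psi|^2\,\dd Y$. Lemma~\ref{lem:line} gives
\[
\int|\nabla\sqrt\varrho|^2\le\sum_i4\int\Bigl|\sum_j\db_jF\Bigr|^2W_N\le N^2\cQ[\Psi].
\]

Now let $N>M$. For $i\in S$ and $|S|\le M$, define
\[
\Gamma_{i,S}:=\min_{l\notin S}|z_l-z_i|-\max_{j\in S}|z_j-z_i|,
\qquad
\chi_{i,S}:=\Bigl(\frac{\Gamma_{i,S}}{r_i}-\frac1{2M}\Bigr)_+ .
\]
Let $0=a_1\le\dots\le a_{M+1}=r_i$ be the $M+1$ smallest of the distances $|z_l-z_i|$. The gap $\Gamma_{i,S}$ is positive only if $S$ consists of the $|S|$ particles nearest to $z_i$, and then it equals $a_{|S|+1}-a_{|S|}$. Hence, for each $i$, at most $M$ of the gaps are positive, and these add up to $r_i$. It follows that $\frac12\le\sum_S\chi_{i,S}\le1$, and so
\[
\frac1{4M}\le\sum_S\chi_{i,S}^2\le1 .
\]
Using the coordinates belonging to $(i,S)$ in each term, we define
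\[
\tilde\varrho(t):=\sum_{i,S}\int\chi_{i,S}^2|\Psi|^2\,\dd Y .
\]
This satisfies the first part of \eqref{eq:gradient}.

For almost every $Y$, no three particles coincide for any value of $t$, and so $r_i>0$ for all $t$. Both $\Gamma_{i,S}$ and $r_i$ are $1$-Lipschitz in $t$, and $\Gamma_{i,S}\le r_i$. Therefore $\chi_{i,S}$ is locally Lipschitz in $t$, with
\[
|\nabla_t\chi_{i,S}|\le\frac2{r_i}\1_{\{\chi_{i,S}>0\}} .
\]
At a singular point of the weight we have $\Gamma_{i,S}\le0$, so $\chi_{i,S}$ vanishes nearby. By Proposition~\ref{prop:hardy} and Fubini's theorem, Lemma~\ref{lem:line} applies to $u=\chi_{i,S}F$ for almost every $Y$. We obtain
\begin{align}
\int\bigl|\nabla\sqrt{\tilde\varrho}\bigr|^2
&\le\sum_{i,S}4\int_{\C^N}\bigl|\db_t(\chi_{i,S}F)\bigr|^2W_N\notag\\
&\le\sum_{i,S}\int_{\C^N}\Bigl[2M\chi_{i,S}^2\sum_{j\in S}\tau_j+8r_i^{-2}\1_{\{\chi_{i,S}>0\}}|\Psi|^2\Bigr].\label{eq:two-terms}
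\end{align}

It remains to count how often a given $\tau_j$ occurs. If $j\in S$ and $\chi_{i,S}>0$, then $|z_j-z_i|<r_i$. For fixed $j$, at most $6M$ indices $i$ satisfy this inequality, by the usual cone argument for nearest neighbors. Indeed, cover the plane by six closed cones with vertex $z_j$ and opening $\pi/3$. Among the points $z_i$ in one cone that satisfy the inequality, choose one farthest from $z_j$. All the others lie within distance $|z_j-z_i|<r_i$ of it, so there are at most $M$ such points by \eqref{eq:r}.

The right side of \eqref{eq:two-terms} is therefore at most $12M^2\cQ[\Psi]+8M\langle\sum_ir_i^{-2}\rangle$. Proposition~\ref{prop:hardy} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}

\subsubsection{The lower bound}
The passage from local uncertainty and local exclusion to a Lieb--Thirring inequality is due to Lundholm and Solovej \cite{LS13}. We use Nam's version of it \cite{Nam23}, which is based on the Besicovitch covering lemma.

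If $N\le2M$, then the Ladyzhenskaya--Gagliardo--Nirenberg inequality and \eqref{eq:gradient-few} give
\[
\int\varrho^2\le CN\int|\nabla\sqrt\varrho|^2\le CM^3\cQ[\Psi].
\]

Let $N>2M$. Every point is the center of a disk $D$, of some radius $R$, with $\int_D\varrho=2M$. On such a disk we use the local form of the same inequality,
\[
\int_D|u|^4\le C\int_D|u|^2\,\Bigl(\int_D|\nabla u|^2+R^{-2}\int_D|u|^2\Bigr),
\]
with $u=\sqrt{\tilde\varrho}$. By \eqref{eq:gradient},
\[
\int_D\varrho^2\le16M^2\int_D\tilde\varrho^{\,2}\le CM^3\Bigl(\int_D\bigl|\nabla\sqrt{\tilde\varrho}\bigr|^2+\frac M{R^2}\Bigr).
\]
Let $\cN_D$ be the number of particles in $D$. If $\cN_D>M$, then $r_j<2R$ for all $z_j\in D$. Hence
\[
\Bigl\langle\sum_j\1_D(z_j)\,r_j^{-2}\Bigr\rangle\ge\frac{\ex{\cN_D}-M}{4R^2}=\frac M{4R^2}.
\]
By the Besicovitch lemma, any bounded set can be covered by a countable family of these disks in which each point lies in at most $C$ members. Summing over the family and exhausting the plane, we find
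\[
\int_\C\varrho^2\le CM^3\Bigl(\int_\C\bigl|\nabla\sqrt{\tilde\varrho}\bigr|^2+\Bigl\langle\sum_jr_j^{-2}\Bigr\rangle\Bigr)\le CM^6\cQ[\Psi],
\]
by Propositions~\ref{prop:hardy} and~\ref{prop:gradient}. Since $M\le(C_0+1)/\sigma$, this proves \eqref{eq:LT}.

\subsubsection{The upper bound}
Let $\Psi$ be the normalized state with $F$ proportional to $F_Ne^{-|Z|^2/2}$, where $F_N$ is the polynomial \eqref{eq:RR}. Then $\db_jF=-\frac12z_jF$. By Lemma~\ref{lem:integrability}(ii) and \eqref{eq:moment} with $B=2$, the state is in the form domain, and
\[
\cQ[\Psi]=\int_\C|x|^2\varrho(x)\,\dd x=\lambda(N).
\]
For $a>0$, the Cauchy--Schwarz inequality gives
\[
aN-\lambda(N)\le\int_\C(a-|x|^2)_+\,\varrho\le\Bigl(\frac{\pi a^3}3\Bigr)^{1/2}\|\varrho\|_{L^2}.
\]
With $a=3\lambda(N)/N$ we get $\int\varrho^2\ge4N^3/(9\pi\lambda(N))$. If $k$ divides $N$, then the equality case of \eqref{eq:lambda-bounds} yields
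\[
K(\alpha)\le\frac{9\pi}4\,\frac{\lambda(N)^2}{N^3}=\frac{9\pi}{16}\,\frac{(\sigma N+\alpha)^2}N .
\]
The condition $\alpha(k+1)\ge2$ is equivalent to $\alpha/\sigma\ge k$. We can therefore choose a multiple $N$ of $k$ for which $y=\sigma N/\alpha$ lies in $[1,2]$. Then
\[
K(\alpha)\le\frac{9\pi}{16}\,\frac{(y+1)^2}y\,\alpha\sigma\le\frac{81\pi}{32}\,\alpha\sigma<8\alpha\sigma .
\]
This completes the proof of \eqref{eq:main}. The remaining assertions follow because $\sigma$ is positive for every $\alpha$ and tends to zero as $\alpha\uparrow2/m$. \qed

\subsection{Proof of Theorem~\ref{thm:second}}

Suppose first that $N>M$, and fix $R>0$. Tile the plane by squares $Q$ of side $R$, and let $n_Q$ be the number of particles in $Q$. The disks $D(z_j,\min(r_j,R)/2)$ with $z_j\in Q$ lie in a square of side $2R$. By \eqref{eq:overlap}, it follows that
\[
\sum_{z_j\in Q}\min(r_j,R)^2\le CMR^2 .
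\]
The Cauchy--Schwarz inequality then gives $n_Q^2\le CM\sum_{z_j\in Q}(1+R^2r_j^{-2})$. Two particles at distance less than $R$ lie in equal or adjacent squares, so
\[
\sum_{i<j}\1_{D(0,R)}(z_i-z_j)\le9\sum_Qn_Q^2\le CM\Bigl(N+R^2\sum_jr_j^{-2}\Bigr).
\]
By the layer-cake formula, $v=\int_0^{\|v\|_{L^\infty}}\1_{D(0,R_h)}\,\dd h$ almost everywhere, where the radii satisfy $\int\pi R_h^2\,\dd h=\int v$. Proposition~\ref{prop:hardy} now yields
\[
\Bigl\langle\sum_{i<j}v(z_i-z_j)\Bigr\rangle\le CM\|v\|_{L^\infty}N+CM^3\Bigl(\int_\C v\Bigr)\cQ[\Psi].
\]
For $N\le M$ this bound holds trivially. If $\int v\le c\sigma^3$ with $c$ small enough, the last term is at most $\frac12\cQ[\Psi]$. The other half of the energy controls the external potential, since
\[
\frac12\cQ[\Psi]+\int_\C V\varrho\ge\int_\C\Bigl(\frac{K(\alpha)}2\varrho^2-V_-\varrho\Bigr)\ge-\frac1{2K(\alpha)}\int_\C V_-^2 .
\]
The theorem follows from \eqref{eq:main}. \qed

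\begin{thebibliography}{MLBD92}

\bibitem[AC79]{AC79} Y.~Aharonov and A.~Casher, \emph{Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field}, Phys. Rev. A \textbf{19} (1979), 2461--2462.

\bibitem[AEG$^+$25]{AEG25} A.~Ataei, A.~Ellingsen, F.~Getzner, T.~Girardot, D.~Lundholm and D.-T.~Nguyen, \emph{Nonlinear Landau levels in the almost-bosonic anyon gas}, arXiv:2510.14679.

\bibitem[ALG25]{ALG25} A.~Ataei, D.~Lundholm and T.~Girardot, \emph{Microscopic derivation of the stationary Chern--Simons--Schr\"odinger equation for almost-bosonic anyons}, arXiv:2504.17488.

\bibitem[ALN24]{ALN24} A.~Ataei, D.~Lundholm and D.-T.~Nguyen, \emph{A generalized Liouville equation and magnetic stability}, arXiv:2404.09332.

\bibitem[CGT01]{CGT01} A.~Cappelli, L.~S.~Georgiev and I.~T.~Todorov, \emph{Parafermion Hall states from coset projections of abelian conformal theories}, Nucl. Phys. B \textbf{599} (2001), 499--530.

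\bibitem[CO18]{CO18} M.~Correggi and L.~Oddis, \emph{Hamiltonians for two-anyon systems}, Rend. Mat. Appl. \textbf{39} (2018), 277--292.

\bibitem[DFT97]{DFT97} G.~Dell'Antonio, R.~Figari and A.~Teta, \emph{Statistics in space dimension two}, Lett. Math. Phys. \textbf{40} (1997), 235--256.

\bibitem[DTT16]{DTT16} N.~Doroud, D.~Tong and C.~Turner, \emph{On superconformal anyons}, J. High Energy Phys. \textbf{01} (2016), 138.

\bibitem[ES09]{ES09} P.~Etingof and E.~Stoica, \emph{Unitary representations of rational Cherednik algebras}, with an appendix by S.~Griffeth, Represent. Theory \textbf{13} (2009), 349--370.

\bibitem[EV02]{EV02} L.~Erd\H{o}s and V.~Vougalter, \emph{Pauli operator and Aharonov--Casher theorem for measure valued magnetic fields}, Comm. Math. Phys. \textbf{225} (2002), 399--421.

\bibitem[FS94]{FS94} B.~L.~Feigin and A.~V.~Stoyanovsky, \emph{Functional models for representations of current algebras and semi-infinite Schubert cells}, Funct. Anal. Appl. \textbf{28} (1994), 55--72.

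\bibitem[GR23]{GR23} T.~Girardot and N.~Rougerie, \emph{A Lieb--Thirring inequality for extended anyons}, Lett. Math. Phys. \textbf{113} (2023).

\bibitem[GW92]{GW92} M.~Greiter and F.~Wilczek, \emph{Exact solutions and the adiabatic heuristic for quantum Hall states}, Nucl. Phys. B \textbf{370} (1992), 577--600.

\bibitem[H\"or65]{Hor65} L.~H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem[JP90]{JP90} R.~Jackiw and S.-Y.~Pi, \emph{Classical and quantal nonrelativistic Chern--Simons theory}, Phys. Rev. D \textbf{42} (1990), 3500--3513.

\bibitem[LL01]{LL01} E.~H.~Lieb and M.~Loss, \emph{Analysis}, second edition, American Mathematical Society, 2001.

\bibitem[LRY19]{LRY19} E.~H.~Lieb, N.~Rougerie and J.~Yngvason, \emph{Local incompressibility estimates for the Laughlin phase}, Comm. Math. Phys. \textbf{365} (2019), 431--470.

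\bibitem[LS13]{LS13} D.~Lundholm and J.~P.~Solovej, \emph{Hardy and Lieb--Thirring inequalities for anyons}, Comm. Math. Phys. \textbf{322} (2013), 883--908.

\bibitem[LS18]{LS18} D.~Lundholm and R.~Seiringer, \emph{Fermionic behavior of ideal anyons}, Lett. Math. Phys. \textbf{108} (2018), 2523--2541.

\bibitem[LT75]{LT75} E.~H.~Lieb and W.~E.~Thirring, \emph{Bound for the kinetic energy of fermions which proves the stability of matter}, Phys. Rev. Lett. \textbf{35} (1975), 687--689.

\bibitem[MLBD92]{MLBD92} M.~V.~N.~Murthy, J.~Law, R.~K.~Bhaduri and G.~Date, \emph{On a class of noninterpolating solutions of the many-anyon problem}, J. Phys. A \textbf{25} (1992), 6163--6168.

\bibitem[Mos94]{Mos94} U.~Mosco, \emph{Composite media and asymptotic Dirichlet forms}, J. Funct. Anal. \textbf{123} (1994), 368--421.

\bibitem[MR91]{MR91} G.~Moore and N.~Read, \emph{Nonabelions in the fractional quantum Hall effect}, Nucl. Phys. B \textbf{360} (1991), 362--396.

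\bibitem[Mus06]{Mus06} M.~Musta\c{t}\u{a}, \emph{Multiplier ideals of hyperplane arrangements}, Trans. Amer. Math. Soc. \textbf{358} (2006), 5015--5023.

\bibitem[Nam23]{Nam23} P.~T.~Nam, \emph{A proof of the Lieb--Thirring inequality via the Besicovitch covering lemma}, Acta Math. Vietnam. \textbf{48} (2023), 75--81.

\bibitem[RR99]{RR99} N.~Read and E.~Rezayi, \emph{Beyond paired quantum Hall states: parafermions and incompressible states in the first excited Landau level}, Phys. Rev. B \textbf{59} (1999), 8084--8092.

\end{thebibliography}

\end{document}
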